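\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\Hy{\mathbb{H}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\R{\mathbb{R}}
\newcommand\F{\mathbb{F}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cW{\mathcal{W}}
\newcommand\fp{\mathfrak{p}}
\newcommand\fq{\mathfrak{q}}
\newcommand\tL{\widetilde{\Lambda}}
\newcommand\eps{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\area}{area}

\begin{document}

\title[Congruence coverings of semi-arithmetic surfaces]{Universal bounds for congruence coverings of semi-arithmetic Riemann surfaces}
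\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove bounds for the congruence coverings of a semi-arithmetic Riemann surface with constants that are explicit and independent of the surface. Every closed hyperbolic surface with algebraic traces has congruence coverings of genus $g\to\infty$ and systole at least $(\frac58-o(1))\log g$. For almost all prime levels, the principal congruence covering has systole at least $(\frac12-\eps)\log g$ and no new eigenvalue below $\frac{8}{81}-\eps$. The proofs combine an interpolation determinant with an entropy inequality along closed geodesics.
\end{abstract}

\maketitle

\section{Introduction}

Let $S=\Gamma\backslash\Hy$ be a closed hyperbolic surface, where $\Hy$ is the upper half-plane and $\Gamma<\PSL(2,\R)$ is a torsion-free cocompact Fuchsian group. The subgroup $\Gamma^{(2)}$ generated by squares has finite index, and its traces generate the \emph{invariant trace field} $K$. Put $S_0=\Gamma^{(2)}\backslash\Hy$. If the traces of $\Gamma$ are algebraic, then $K$ is a number field and $\Gamma^{(2)}$ can be reduced modulo all but finitely many prime ideals $\fp$ of $\cO_K$. The kernel defines the \emph{principal congruence covering} $S_\fp\to S_0$ (see \S\ref{congruence}).

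We study two invariants of these coverings. One is the systole $\sys(S_\fp)$, the length of a shortest closed geodesic. The other is the bottom of the \emph{new} spectrum, that is, the spectrum of the Laplacian on functions orthogonal to those lifted from $S_0$. In the arithmetic case both satisfy bounds with absolute constants.

\begin{example}\label{ex}
Suppose that $S_0$ is a congruence arithmetic surface, and let $g(\cdot)$ denote the genus.
\begin{enumerate}[label=(\roman*)]
\item One has $\sys(S_\fp)\ge\frac43\log g(S_\fp)-c$, with $c$ independent of $\fp$ (see \cite{BS,KSV}).
\item Every positive eigenvalue of $S_\fp$ is at least $\frac3{16}$ (see \cite{Sel}, and \cite{BB} for a stronger bound over any number field).
\end{enumerate}
\end{example}

Following Schmutz Schaller and Wolfart \cite{SW}, $S$ is called \emph{semi-arithmetic} if $K$ is totally real and all traces are algebraic integers. It is natural to ask how much of Example \ref{ex} holds in this larger class. Cosac and D\'oria \cite{CD} extended (i), with $\frac43$ replaced by a positive constant depending on $S$. When $S$ has a modular embedding into a quotient of $\Hy^r$ they obtained the constant $\frac4{3r}$, which tends to zero as $r$ grows.

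As for (ii), the expansion theorems of \cite{BG,SGV}, together with \cite{Bro}, give a gap that is uniform in $\fp$ but depends on $S$. The explicit constants obtained by that method are extremely small and depend on the generators \cite{Kow}. The bounds of Sarnak and Xue \cite{SX} and of Gamburd \cite{Gam} are much larger. They come from counting points in an ambient arithmetic group, of which a non-arithmetic surface group is only a very sparse subset.

We show that both properties hold with absolute constants for most primes. No modular embedding is needed, and the traces need only be algebraic. We say that a statement holds for \emph{almost all} $\fp$ if, for some $\delta>0$, it fails for only $O(X^{1-\delta})$ prime ideals of norm at most $X$.

\begin{theorem}\label{sys:thm}
Let $S$ be a closed hyperbolic surface with algebraic traces.
\begin{enumerate}[label=(\roman*)]
\item For every $\eps>0$ and almost all $\fp$,
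\[\sys(S_\fp)\ge\Big(\frac12-\eps\Big)\log g(S_\fp).\]
\item There are congruence coverings $S_i\to S$ with $g(S_i)\to\infty$ and
\[\sys(S_i)\ge\Big(\frac58-o(1)\Big)\log g(S_i).\]
\end{enumerate}
\end{theorem}

Both constants exceed $\frac4{3r}$ as soon as $r\ge3$. In (i), a union bound over closed geodesics would give $\frac13$, which is also the girth constant proved in \cite{GHSSV} for random Cayley graphs of $\SL(2,\F_p)$. Larger constants are known when the surfaces may be chosen freely (see for instance \cite{Cai}). Here the base is prescribed and only congruence coverings are allowed.

Our second theorem is an analogue of Selberg's $\frac3{16}$ theorem.

\begin{theorem}\label{gap:thm}
Let $S$ be a closed hyperbolic surface with algebraic traces and let $\eps>0$. For almost all $\fp$, every new eigenvalue of $S_\fp$ is at least $\frac8{81}-\eps$. In particular,
\[\lambda_1(S_\fp)\ge\min\Big\{\lambda_1(S_0),\ \frac8{81}-\eps\Big\}.\]
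\end{theorem}

Theorems \ref{sys:thm}(ii) and \ref{gap:thm} follow from a count of closed geodesics. Let $\pi_\fp(L)$ be the number of oriented closed geodesics of $S_0$, primitive or not, that have length at most $L$ and lift to closed geodesics of the same length on $S_\fp$. Write $p=N(\fp)$ for the norm of $\fp$.

\begin{theorem}\label{count:thm}
Let $S$ be a closed hyperbolic surface with algebraic traces and let $\eps>0$. For almost all $\fp$,
\[\pi_\fp(t\log p)\le p^{\left(2\sqrt{t/3}-1\right)^2+\eps}\qquad\text{for all }1\le t\le7.\]
\end{theorem}

We do not reach the arithmetic constants $\frac43$ and $\frac3{16}$, we do not claim that ours are optimal, and our method does not remove the exceptional primes.

The article is organised as follows. Section \ref{back} fixes notation and collects standard facts.

In Section \ref{collisions} we bound the number of elements of a ball in $\Gamma^{(2)}$ that become congruent to one another, summed over all primes. Every such congruence contributes a prime factor to a single interpolation determinant. This idea comes from Gallagher's larger sieve \cite{Gal} and from the determinant method of Bombieri--Pila, Heath-Brown and Salberger \cite{BP,HB,Sal}; see also \cite{HV}. The geometric input is that the ball is in almost general position for polynomial interpolation.

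In Section \ref{counting} we pass from balls to closed geodesics and prove Theorem \ref{count:thm}. From each starting point on a geodesic we mark the shortest arc that is not determined by its residue modulo $\fp$. This defines a monotone map of a circle. Averaging entropies along a periodic orbit, as in Han's inequality \cite{CT}, bounds the number of geodesics in terms of the rotation number.

Section \ref{applications} contains the proofs of Theorems \ref{sys:thm} and \ref{gap:thm}. The second of these uses the multiplicity argument of Sarnak and Xue \cite{SX}.

\section{Background}\label{back}

Throughout, $S=\Gamma\backslash\Hy$ is a closed hyperbolic surface with algebraic traces. We put $\Lambda=\Gamma^{(2)}$ and denote by $\tL$ its preimage in $\SL(2,\R)$. Implied constants may depend on $S$ and on the parameters $\eps$ and $\eta$, but never on $\fp$.

\subsection{Groups and geometry}\label{geometry}

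For $x\in\Lambda$ put $|x|=d(i,xi)$, so that $|xy|\le|x|+|y|$ and $|x^{-1}|=|x|$. Every $w\ne1$ in $\Lambda$ is hyperbolic, with translation length $\ell(w)\ge\sys(S_0)$. Oriented closed geodesics of $S_0$ correspond to nontrivial conjugacy classes of $\Lambda$. Let $\delta_0$ be the diameter of $S_0$.

The orbit $\Lambda i$ is uniformly separated. Hence the number of its points in a set $E\subset\Hy$ is at most a constant times the area of the $1$-neighbourhood of $E$. In particular, there are $O(e^R)$ elements with $|x|\le R$. A conjugacy class of length at most $L$ has a representative with $|w|\le L+2\delta_0$, so there are $O(e^L)$ such classes.

We will cut closed geodesics into blocks. Given a sequence $(b_j)_{j\in\Z}$ in $\Lambda$, write $b[j,j')=b_jb_{j+1}\cdots b_{j'-1}$.

\begin{lemma}\label{blocks}
Let $w\in\Lambda\setminus\{1\}$ have $\ell(w)\le L$, and let $k\ge1$. There is a $k$-periodic sequence $(b_j)$ in $\Lambda$ such that:
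\begin{enumerate}[label=(\roman*)]
\item $|b_j|\le L/k+2\delta_0$ for every $j$;
\item $b[j,j+k)$ is conjugate to $w$ for every $j$;
\item for $1\le a\le k$, the tuple $(b_j,\dots,b_{j+a-1})$ belongs to a set of at most $C^a$ tuples that depends only on $a$ and on the product $b[j,j+a)$. Here $C$ depends only on $S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take points $z_j$ on the axis of $w$, spaced $\ell(w)/k$ apart, with $z_{j+k}=wz_j$. Choose $g_j\in\Lambda$ with $d(g_ji,z_j)\le\delta_0$ and $g_{j+k}=wg_j$, and put $b_j=g_j^{-1}g_{j+1}$. This gives (i) and (ii).

By convexity of the distance function, $b[j,j+t)\,i$ lies within $2\delta_0$ of the point at fraction $t/a$ along the segment from $i$ to $b[j,j+a)\,i$. So each partial product has $O(1)$ possible values, which gives (iii).
\end{proof}

\subsection{Congruence subgroups}\label{congruence}

The $K$-span $A$ of $\tL$ in $\mathrm{M}(2,\R)$ is a quaternion algebra over $K$ \cite[Theorem 3.2.1]{MR}. Fix a basis $1,\iota,\jmath,\iota\jmath$ of $A$ with $\iota\jmath=-\jmath\iota$ and $\iota^2,\jmath^2\in\cO_K\setminus\{0\}$. It is also an $\R$-basis of $\mathrm{M}(2,\R)$. We write $\alpha_0(x),\dots,\alpha_3(x)$ for the coordinates of $x$, so that $\tr x=2\alpha_0(x)$.

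Fix a finite symmetric generating set of $\tL$. Choose a positive integer $m$, divisible by $2\iota^2\jmath^2$, such that $m\alpha_\nu(x)\in\cO_K$ for each generator $x$. Then $\tL$ lies in the ring $\cQ$ spanned by our basis over $\cO_K[1/m]$. For $\fp\nmid m$ we have $\cQ/\fp\cQ\cong\mathrm{M}(2,\cO_K/\fp)$, and so a homomorphism
\[\Lambda\longrightarrow\PSL(2,\cO_K/\fp).\]
Its kernel is the \emph{principal congruence subgroup} $\Lambda(\fp)$, and $S_\fp=\Lambda(\fp)\backslash\Hy$. For semi-arithmetic $\Gamma$ and all but finitely many $\fp$, this is the group $\Gamma^{(2)}(\fp)$ of \cite{CD}. A \emph{congruence covering} is one whose group contains a finite intersection of such kernels. Note that $\pi_\fp(L)$ counts the nontrivial conjugacy classes of $\Lambda$ that lie in $\Lambda(\fp)$ and have length at most $L$.

\begin{lemma}\label{height}
There is a constant $C$ with the following property. For each $R\ge1$ there is a power $n\le e^{CR}$ of $m$ such that, for every $x\in\tL$ with $|x|\le R$, the numbers $n\alpha_\nu(x)$ lie in $\cO_K$ and all their Galois conjugates have absolute value at most $e^{CR}$.
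\end{lemma}

\begin{proof}
By the Milnor--Schwarz Lemma, $x$ is a product of $O(R)$ generators. Multiplication by a generator multiplies the common denominator of the coordinates by at most $m$, and their largest conjugate by a bounded factor.
\end{proof}

A prime ideal has \emph{degree one} if its norm is a rational prime. Only $O(X^{1/2})$ prime ideals of norm at most $X$ fail to have degree one. By the prime ideal theorem, $\gg X/\log X$ of them have degree one. We recall a standard case of strong approximation.

\begin{lemma}\label{onto}
For all but finitely many $\fp$ of degree one, $\Lambda/\Lambda(\fp)\cong\PSL(2,\F_p)$. In particular $g(S_\fp)\asymp p^3$.
\end{lemma}

\begin{proof}
By Dickson's theorem \cite[II.8.27]{Hup}, a proper subgroup of $\PSL(2,\F_p)$, $p\ge5$, is metabelian or isomorphic to $A_4$, $S_4$ or $A_5$. It therefore satisfies the law $[[x_1^{60},x_2^{60}],[x_3^{60},x_4^{60}]]=1$. Since $\Lambda$ contains a free group of rank $4$, this word has a nontrivial value in $\Lambda$. That value lies in only finitely many $\Lambda(\fp)$.
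\end{proof}

\subsection{Entropy}\label{entropy}

Let $H$ denote the Shannon entropy of a random variable with finitely many values. We use the following facts \cite[Chapter 2]{CT}. A variable with at most $M$ values has entropy at most $\log M$, with equality for the uniform distribution. If $Z'$ takes at most $M$ values once $Z$ is given, then $H(Z,Z')\le H(Z)+\log M$. Finally, entropy is submodular:
\[H(Z_1,Z_2,Z_3)+H(Z_2)\le H(Z_1,Z_2)+H(Z_2,Z_3).\]

\section{Congruences between short elements}\label{collisions}

For $\fp\nmid m$ and $R>0$, define
\[X_\fp(R)=\{x\in\Lambda\ :\ |x|\le R,\text{ and }x^{-1}y\in\Lambda(\fp)\text{ for some }y\ne x\text{ with }|y|\le R\}.\]
The aim of this section is the following estimate.

\begin{prop}\label{sieve}
For $R\ge1$ we have $\displaystyle\sum_{\fp\nmid m}\#X_\fp(R)\ll R^2e^{4R/3}$.
\end{prop}

\subsection{General position}

Let $\|\cdot\|$ be the Euclidean norm on $\mathrm{M}(2,\R)=\R^4$. For $x\in\SL(2,\R)$ we have $\|x^{-1}\|=\|x\|$ and $\|x\|^2=2\cosh d(i,xi)$. Put
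\[B(T)=\{x\in\tL:\|x\|\le T\},\]
so that $\#B(T)\ll T^2$. We first show that few points of $B(T)$ are close to each other in $\R^4$.

\begin{lemma}\label{pairs}
Let $T\ge2$ and $\Delta>0$. The number of pairs $x\ne y$ in $B(T)$ with $\|x-y\|\le\Delta$ is $O(T\Delta^3\log T)$.
\end{lemma}

\begin{proof}
Put $w=x^{-1}y$, so that $y-x=x(w-1)$. Since $w$ is either $-1$ or hyperbolic with $\ell(w)\ge\sys(S_0)$,
\begin{equation}\label{detgap}
|\det(y-x)|=|\det(w-1)|=|2-\tr w|\gg1.
\end{equation}
Hence $\|w-1\|\gg1$, and there are no pairs unless $\Delta\gg1$.

The pairs with $\|x\|\le2\Delta$ number $O(\min\{T,\Delta\}^4)=O(T\Delta^3)$. We sort the others into dyadic ranges
\[U<\|x\|\le2U,\qquad W<\|w-1\|\le2W,\]
where $2\Delta\le U\le T$. Here $w\neq-1$. Also $1\ll W\ll U\Delta$, because $w-1=x^{-1}(y-x)$.

Write $x=k\,\mathrm{diag}(\tau,\tau^{-1})\,k'$ with $k,k'\in\mathrm{SO}(2)$ and $\tau\asymp U$, and let $u$ be the first row of $k'$. The first row of $k^{-1}(y-x)$ is $\tau u(w-1)$, so
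\begin{equation}\label{smallrow}
|u(w-1)|\ll\Delta/U.
\end{equation}

\emph{The number of $x$ for a given $w$.} The larger singular value of $w-1$ is $\asymp W$. So \eqref{smallrow} confines the unit vector $u$ to two arcs of length $O(\Delta/(UW))$ determined by $w$. The point $x^{-1}i$ lies at distance $2\log U+O(1)$ from $i$, in a direction determined by $u$. By the area bound of \S\ref{geometry}, the number of possible $x$ is
\[\ll U^2\cdot\frac{\Delta}{UW}+1\ll\frac{U\Delta}{W}.\]

\emph{The number of $w$.} By \eqref{smallrow}, the smaller singular value of $w-1$ is $O(\Delta/U)$. Together with \eqref{detgap} this gives
\[1\ll|2-\tr w|\ll V,\qquad\text{where }V=W\Delta/U\ll T^2.\]
So the length $\ell=\ell(w)$ satisfies $e^{\ell/2}\ll V$. If $r$ is the distance from $i$ to the axis of $w$, then
\[\sinh\tfrac12d(i,wi)=\cosh r\,\sinh\tfrac12\ell.\]
Since $\|w\|\ll W$, it follows that $e^r\ll We^{-\ell/2}$.

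Fix $w_0\in\Lambda$ of length $\ell$. Its conjugates $g^{-1}w_0g$ whose axes pass within distance $r$ of $i$ come from points $gi$ within distance $r$ of the axis of $w_0$. Modulo $\langle w_0\rangle$, we may assume that $gi$ projects into a fixed segment of length $\ell$ on that axis. The area bound gives $O(\ell e^r)$ such points. Each conjugacy class therefore contributes $O(\ell We^{-\ell/2})$ elements $w$. There are $O(e^n)$ classes of length at most $n$, so the number of $w$ is
\[\ll\sum_{n\le2\log V+O(1)}e^n\cdot nWe^{-n/2}\ll WV\log T.\]

Multiplying the two bounds, we get $O(W\Delta^2\log T)$ pairs for each $(U,W)$. Now sum over dyadic $W\ll U\Delta$ and $U\le T$.
\end{proof}

\begin{lemma}\label{interp}
There is an absolute constant $C_0$ with the following property. Let $D\ge1$, and let $Y$ be a subset of the unit ball of $\R^4$ whose points are at mutual distance at least $1/D$. Then every function on $Y$ is the restriction of a polynomial of degree at most $C_0D$.
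\end{lemma}

\begin{proof}
Let $n$ be odd and let $\mathsf{T}_n$ be the Chebyshev polynomial of degree $n$. Then
\[f(t)=\left(\frac{\mathsf{T}_n(t/2)}{nt/2}\right)^6\]
is an even polynomial with $f(0)=1$ and $0\le f(t)\le(2/(nt))^6$ for $0<t\le2$. For each $y\in Y$, the function $x\mapsto f(\|x-y\|)$ is a polynomial of degree less than $6n$. Since $DY$ is a $1$-separated subset of $\R^4$,
\[\sum_{x\in Y\setminus\{y\}}f(\|x-y\|)\le\Big(\frac{2D}n\Big)^6\sum_{x\in Y\setminus\{y\}}\frac1{(D\|x-y\|)^6}\ll\Big(\frac Dn\Big)^6,\]
with an absolute implied constant. If $n/D$ exceeds a suitable absolute constant, the matrix $(f(\|x-y\|))_{x,y\in Y}$ is strictly diagonally dominant, hence invertible.
\end{proof}

\subsection{The determinant}

\begin{proof}[Proof of Proposition \ref{sieve}]
Put $T=2e^{R/2}$, so that $B(T)$ contains both lifts of every $x$ with $|x|\le R$. Let $N=\#B(T)$. Let $h(D)$ be the dimension of the space of functions on $B(T)$ given by polynomials of degree at most $D$. Then $h(D)=N$ for large $D$.

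By Lemma \ref{pairs}, all but $O(T^4D^{-3}\log T)$ points of $B(T)$ are at distance more than $T/D$ from all the others. Applying Lemma \ref{interp} to these points, scaled by $1/T$, we obtain
\[N-h(D)\ll\min\{T^2,\ T^4D^{-3}\log T\}\qquad(D\ge1).\]
Choose monomials $M_1,\dots,M_N$ in $\alpha_0,\dots,\alpha_3$ that form a basis of the functions on $B(T)$, in such a way that exactly $h(D)$ of them have degree at most $D$, for every $D$. Splitting the sum below at $D=T^{2/3}$, we get
\begin{equation}\label{degrees}
\sum_{j=1}^N\deg M_j=\sum_{D\ge0}(N-h(D))\ll T^{8/3}\log T.
\end{equation}

Let $n$ be the integer given by Lemma \ref{height} for a radius $R+O(1)$ that covers $B(T)$, and put
\[\Xi=\det\big(M_j(nx)\big)_{x\in B(T),\ 1\le j\le N}.\]
This is a nonzero element of $\cO_K$. Every Galois conjugate of an entry in column $j$ has absolute value at most $T^{O(\deg M_j)}$. By \eqref{degrees},
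\begin{equation}\label{normbound}
\log|N_{K/\Q}(\Xi)|\ll N\log N+T^{8/3}\log^2T\ll R^2e^{4R/3}.
\end{equation}

Now let $\fp\nmid m$, and divide $B(T)$ into congruence classes modulo $\fp\cQ$. Rows indexed by the same class are congruent modulo $\fp$. Each $x\in X_\fp(R)$ has a lift lying in a class with at least two elements. In every class, subtract one row from all the others. This produces at least $\frac12\#X_\fp(R)$ rows divisible by $\fp$, so
\[\mathrm{ord}_\fp(\Xi)\ge\tfrac12\#X_\fp(R).\]
Multiply by $\log N(\fp)$, sum over $\fp$, and use \eqref{normbound}.
\end{proof}

\begin{definition}
Let $0<\eta<\frac12$. A prime ideal $\fp\nmid m$ of norm $p$ is \emph{$\eta$-good} if it has degree one, satisfies the conclusion of Lemma \ref{onto}, and
\begin{equation}\label{good}
\#X_\fp(R)\le e^{4/3}\,e^{4R/3}\,p^{-1+\eta}\qquad\text{for all }0<R\le7\log p.
\end{equation}
\end{definition}

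\begin{lemma}\label{mostgood}
Almost all prime ideals are $\eta$-good.
\end{lemma}

\begin{proof}
If \eqref{good} fails, then $\#X_\fp(n)>e^{4n/3}p^{-1+\eta}$ for the integer $n=\lceil R\rceil$. For a fixed $n$, Proposition \ref{sieve} shows that this happens for $O(n^2X^{1-\eta})$ primes of norm at most $X$. Summing over $n\le7\log X+1$ gives $O(X^{1-\eta}\log^3X)$ exceptions. The other two conditions exclude $O(X^{1/2})$ primes.
\end{proof}

\section{Closed geodesics in congruence coverings}\label{counting}

The next proposition concerns a single prime. Apart from its hypothesis, it uses only that $\Lambda(\fp)$ is normal in $\Lambda$.

\begin{prop}\label{rotation}
Let $L\ge1$ and $u\ge0$. Suppose that $\#X_\fp(R)\le e^{4/3}e^{4R/3-u}$ for all $0<R\le L$. Then
\[\pi_\fp(L)\le\exp\Big(\big(\sqrt{4L/3}-\sqrt u\,\big)^2+O(L^{2/3})\Big).\]
\end{prop}

\begin{proof}
Since $\pi_\fp(L)\ll e^L$, we may assume that $L$ is large. We may also assume that $\pi_\fp(L)>0$. Fix an even integer $k\asymp L^{1/3}$ and put $\rho=L/k+2\delta_0$, so that $k\rho/2\le L$. To each class counted by $\pi_\fp(L)$, attach one sequence $(b_j)$ as in Lemma \ref{blocks}. Distinct classes receive distinct sequences. We have $|b[j,j+a)|\le a\rho$ and $b[j,j+k)\in\Lambda(\fp)\setminus\{1\}$.

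\medskip
\noindent\emph{Step 1: ambiguous arcs.} For a given sequence, call the interval $[j,j+a)$ \emph{ambiguous} if $b[j,j+a)\in X_\fp(a\rho)$.

Every interval of length $k/2$ is ambiguous. Indeed, $b[j,j+k/2)$ and $b[j+k/2,j+k)^{-1}$ are distinct and congruent modulo $\Lambda(\fp)$. Let $a(j)\in[1,k/2]$ be the least length of an ambiguous interval starting at $j$, and put
\[f(j)=j+a(j).\]
Then $f(j+k)=f(j)+k$.

The map $f$ is nondecreasing. To see this, suppose that $[j+1,j+1+a)$ is ambiguous, and let $y\neq b[j+1,j+1+a)$ be a congruent element with $|y|\le a\rho$. Then the element $b_jy$ shows that $[j,j+1+a)$ is ambiguous. Hence $f(j)\le f(j+1)$.

There are at most $k^k$ possible maps $f$. Fix a set $\cW$ of our sequences that all give the same map, with
\begin{equation}\label{pigeon}
\#\cW\ge k^{-k}\pi_\fp(L).
\end{equation}

\medskip
\noindent\emph{Step 2: a periodic orbit.} The map induced by $f$ on $\Z/k\Z$ has a cycle, say with $n$ elements. List the integers whose residues belong to this cycle in increasing order as $(j_t)_{t\in\Z}$, so that $j_{t+n}=j_t+k$.

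On this set of integers $f$ is a bijection, since it permutes the residues and commutes with translation by $k$. It is also nondecreasing. So there is $r\ge1$ with $f(j_t)=j_{t+r}$ for all $t$. Put $\theta=r/n$. Then
\begin{equation}\label{meanlength}
\frac1n\sum_{t=0}^{n-1}a(j_t)=\frac1n\sum_{t=0}^{n-1}(j_{t+r}-j_t)=\theta k.
\end{equation}
In particular, $1/k\le\theta\le1/2$.

\medskip
\noindent\emph{Step 3: entropy.} Choose a sequence from $\cW$ uniformly at random. Let $H[j,j')$ be the entropy of the tuple $(b_j,\dots,b_{j'-1})$, and define
\[E(v)=\frac1n\sum_{t=0}^{n-1}H[j_t,j_{t+v}),\qquad0\le v\le n.\]
For $1\le v\le n-1$, submodularity gives
\[H[j_t,j_{t+v+1})+H[j_{t+1},j_{t+v})\le H[j_t,j_{t+v})+H[j_{t+1},j_{t+v+1}).\]
Averaging over $t$ shows that $E$ is concave. Since $E(0)=0$ and $n-r\ge r$,
\begin{equation}\label{concave}
E(n-r)\le\frac{1-\theta}{\theta}\,E(r).
\end{equation}

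We bound $E(r)$ from above. The interval $[j_t,j_{t+r})$ is ambiguous for every sequence in $\cW$, so the product over it lies in $X_\fp(a(j_t)\rho)$. By Lemma \ref{blocks}(iii) and the hypothesis,
\[H[j_t,j_{t+r})\le\tfrac43a(j_t)\rho-u+O(k).\]
Using \eqref{meanlength} and $k\rho=L+O(k)$, we get
\begin{equation}\label{upper}
E(r)\le\tfrac43\theta L-u+O(k).
\end{equation}

Next we bound $E(n-r)$ from below. Put $x=b[j_t,j_{t+r}-1)$. By the minimality of $a(j_t)$, this interval is empty or not ambiguous. So $x$ is the only element of its coset modulo $\Lambda(\fp)$ with $|x|\le(a(j_t)-1)\rho$. That coset is determined by the remaining blocks, because
\[x\cdot b[j_{t+r}-1,j_t+k)\in\Lambda(\fp).\]
Thus the blocks indexed by $[j_{t+r}-1,j_{t+n})$ determine $x$. By Lemma \ref{blocks}(iii), they determine the whole sequence up to $C^k$ possibilities. The single block $b_{j_{t+r}-1}$ takes $O(e^\rho)$ values. Therefore
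\[\log\#\cW\le H[j_{t+r},j_{t+n})+\rho+O(k),\]
and averaging over $t$ gives
\begin{equation}\label{lower}
\log\#\cW\le E(n-r)+L/k+O(k).
\end{equation}

\medskip
\noindent\emph{Step 4: conclusion.} Combine \eqref{pigeon} with \eqref{concave}, \eqref{upper} and \eqref{lower}, and recall that $1/\theta\le k$. This yields
\[\log\pi_\fp(L)\le(1-\theta)\Big(\frac{4L}3-\frac u\theta\Big)+\frac Lk+O(k^2).\]
The last two terms are $O(L^{2/3})$. By the inequality of arithmetic and geometric means, the first term is
\[\frac{4L}3+u-\Big(\frac{4\theta L}3+\frac u\theta\Big)\le\big(\sqrt{4L/3}-\sqrt u\,\big)^2.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{count:thm}]
Let $\fp$ be $\eta$-good and let $1\le t\le7$. Proposition \ref{rotation} applies with $L=t\log p$ and $u=(1-\eta)\log p$. It gives
\[\frac{\log\pi_\fp(t\log p)}{\log p}\le\big(2\sqrt{t/3}-\sqrt{1-\eta}\,\big)^2+O\big((\log p)^{-1/3}\big).\]
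If $\eta$ is small in terms of $\eps$ and $p$ is large, the right-hand side is at most $(2\sqrt{t/3}-1)^2+\eps$. Lemma \ref{mostgood} finishes the proof.
\end{proof}

\section{Applications}\label{applications}

We will use two values of the bound in Theorem \ref{count:thm}:
\[\pi_\fp\big(\tfrac{75}{16}\log p\big)\le p^{9/4+\eps}\qquad\text{and}\qquad\pi_\fp\big(\tfrac{27}4\log p\big)\le p^{4+\eps}.\]

\subsection{Systolic growth}

\begin{proof}[Proof of Theorem \ref{sys:thm}]
(i) Let $\fp$ be $\eta$-good with $p$ large, and put $\ell=\sys(S_\fp)$. Since $\log g(S_\fp)=3\log p+O(1)$, we may assume that $\ell\le3\log p$.

Apply Lemma \ref{blocks} with $k=2$ to an element of $\Lambda(\fp)$ of length $\ell$. The elements $b_0$ and $b_1^{-1}$ are distinct and congruent modulo $\Lambda(\fp)$. Hence $X_\fp(\ell/2+2\delta_0)$ is not empty. By \eqref{good} we have $e^{2\ell/3}\gg p^{1-\eta}$, that is,
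\[\ell\ge\tfrac32(1-\eta)\log p-O(1)=\tfrac12(1-\eta)\log g(S_\fp)-O(1).\]
Take $\eta$ small and apply Lemma \ref{mostgood}.

\medskip
(ii) Let $\eps>0$. Take a prime $\fp$ of large norm $p$ that satisfies the conclusion of Theorem \ref{count:thm}, and put $L=\frac{75}{16}\log p$. At most $p^{9/4+\eps}$ nontrivial conjugacy classes of $\Lambda$ lie in $\Lambda(\fp)$ and have length at most $L$. We remove them with a second prime.

For each such class $[w]$, the number $\tr^2w-4$ is nonzero. By Lemma \ref{height} it is divisible by only $O(L)$ prime ideals not dividing $m$. Altogether these numbers have $O(Lp^{9/4+\eps})$ such prime divisors. So there is a prime ideal $\fq\nmid m$ that divides none of them, with
\[N(\fq)\le p^{9/4+2\eps}.\]

Let $\Lambda_1(\fq)<\Lambda$ be the preimage of the upper triangular unipotent subgroup of $\PSL(2,\cO_K/\fq)$. It has index at most $N(\fq)^2$, and its elements satisfy $\tr^2w\equiv4\pmod\fq$. Hence
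\[\Lambda'=\Lambda(\fp)\cap\Lambda_1(\fq)\]
has no nontrivial element of length at most $L$, and
\[[\Lambda:\Lambda']\le p^3N(\fq)^2\le p^{15/2+4\eps}.\]
The congruence covering $S'=\Lambda'\backslash\Hy$ therefore satisfies
\[\sys(S')\ge\frac{75}{16}\log p\qquad\text{and}\qquad\log g(S')\le\Big(\frac{15}2+4\eps\Big)\log p+O(1).\]
Its genus tends to infinity with $p$, since its systole does. As $\frac{75}{16}\big/\frac{15}2=\frac58$, the result follows on letting $\eps\to0$ and $p\to\infty$ along a diagonal sequence.
\end{proof}

\subsection{Spectral gap}

We recall the Selberg trace formula \cite[Chapter 9]{Bus}. Let $\Sigma$ be a closed hyperbolic surface with eigenvalues $\frac14+r_j^2$. Let $\phi$ be an even smooth function of compact support, and put $\widehat\phi(r)=\int\phi(v)e^{irv}\,dv$. Then
\[\sum_j\widehat\phi(r_j)=\frac{\area(\Sigma)}{4\pi}\int_\R r\tanh(\pi r)\,\widehat\phi(r)\,dr+\sum_{[w]}\frac{\ell_0(w)\,\phi(\ell(w))}{2\sinh(\ell(w)/2)}.\]
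The last sum is over the nontrivial conjugacy classes of $\pi_1(\Sigma)$, and $\ell_0(w)\le\ell(w)$ is the length of the underlying primitive geodesic.

\begin{proof}[Proof of Theorem \ref{gap:thm}]
Let $0<\eta<\frac12$. Take $\fp$ of degree one and of large norm $p$, satisfying the conclusion of Lemma \ref{onto} and that of Theorem \ref{count:thm} with $\eta$ in place of $\eps$. Almost all primes qualify. Put $L=\frac{27}4\log p$.

We first claim that
\begin{equation}\label{weighted}
e^{-\ell/2}\pi_\fp(\ell)\ll p^{5/8+\eta}\qquad\text{for }0\le\ell\le L.
\end{equation}
For $\ell\le\log p$ this follows from $\pi_\fp(\ell)\ll e^\ell$. For $\ell=t\log p$ with $1\le t\le\frac{27}4$, the left-hand side is at most $p^{F(t)+\eta}$, where
\[F(t)=\big(2\sqrt{t/3}-1\big)^2-\frac t2=\frac{5t}6-4\sqrt{\frac t3}+1.\]
The function $F$ is convex, with $F(1)<0$ and $F(\frac{27}4)=\frac58$. This proves \eqref{weighted}.

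Fix an even smooth function $\psi$ that is positive on $(-\frac12,\frac12)$ and zero elsewhere. Put $\phi(v)=(\psi*\psi)(v/L)$. Then $\phi$ is bounded uniformly in $L$ and supported in $[-L,L]$, and
\[\widehat\phi(r)=L\,\widehat\psi(Lr)^2\]
is nonnegative for real and for purely imaginary $r$.

Apply the trace formula to $\Sigma=S_\fp$. The area term is $O(p^3)$. Each conjugacy class of $\Lambda$ contained in $\Lambda(\fp)$ splits into at most $[\Lambda:\Lambda(\fp)]\le p^3$ classes of $\Lambda(\fp)$. Grouping lengths into intervals of length one and using \eqref{weighted}, we find
\begin{equation}\label{tracebound}
\sum_j\widehat\phi(r_j)\ll p^3L^2p^{5/8+\eta}.
\end{equation}

Suppose that $s(1-s)$ is a new eigenvalue of $S_\fp$, with $\frac12<s\le1$. The new part of its eigenspace is a representation of $\PSL(2,\F_p)$ with no nonzero invariant vector. By Frobenius' bound it has dimension at least $(p-1)/2$ (cf.\ \cite{SX}). The corresponding spectral parameter is $r=i(s-\frac12)$, and
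\[\widehat\phi(r)\ge\Big(\int_{(1-\eta)/2}^{1/2}\psi(v)e^{(s-1/2)Lv}\,dv\Big)^2\gg e^{(1-\eta)(s-1/2)L}.\]
All terms on the left of \eqref{tracebound} are nonnegative, so
\[p\cdot p^{\frac{27}4(1-\eta)(s-\frac12)}\ll p^{3+\frac58+\eta}\log^2p.\]
For large $p$ this forces
\[(1-\eta)\Big(s-\frac12\Big)\le\frac4{27}\Big(\frac{21}8+2\eta\Big)=\frac7{18}+\frac{8\eta}{27}.\]
As $\eta\to0$, the resulting upper bound for $s$ tends to $\frac12+\frac7{18}=\frac89$. For $\eta$ small in terms of $\eps$ we conclude that $s(1-s)\ge\frac8{81}-\eps$.
\end{proof}

\end{document}
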